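\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amssymb,amsmath}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lmma}[dfn]{Lemma}
\newtheorem{ppsn}[dfn]{Proposition}
\newtheorem{crlre}[dfn]{Corollary}
\newtheorem{xmpl}[dfn]{Example}
\numberwithin{equation}{section}

\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\cll}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sdim}{\mathcal{S}\mathrm{dim}}
\newcommand{\prf}{\noindent{\it Proof\/}: }
\newcommand{\qed}{\mbox{}\hfill$\Box$\vspace{1ex}}

\begin{document}
\title{Finite summability and hyperfiniteness}
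\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the algebra of every finitely summable spectral triple generates a hyperfinite von Neumann algebra, and that all hyperfinite von Neumann algebras on a separable Hilbert space arise in this way. No trace, symmetry or regularity is assumed. Operators that are block diagonal modulo a Schatten class also generate a hyperfinite algebra, and H\"older elements of a $C^*$-algebra of polynomial growth generate only nuclear subalgebras. For a homogeneous space of a compact quantum group, finite spectral dimension in the sense of Chakraborty and Pal therefore forces hyperfiniteness. Whenever the invariant state is a trace, we identify this dimension with the decay exponent of a return probability.
\end{abstract}

\section{Introduction}
Underneath every geometry there is a measure space. In noncommutative geometry the geometry is a spectral triple $(\cla,\clh,D)$, the measure space is the von Neumann algebra $\cla''$, and the geometry is finite dimensional when $D$ is finitely summable. Noncommutative measure spaces come in great variety, and one would like to know which of them can carry a finite dimensional geometry.

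The first evidence is due to Connes (\cite{con89}). From a finitely summable triple he obtained a hypertrace for $\cla$, and he deduced that the reduced $C^*$-algebra of a nonamenable group has no such triple. A hypertrace for a whole II$_1$ factor implies hyperfiniteness (\cite{con76}), but a hypertrace for a weakly dense subalgebra does not. For instance, Brown (\cite{bro}) found weakly dense quasidiagonal $C^*$-algebras in all separable McDuff factors. Voiculescu (\cite{voi79,voi90}) related summability to his quasicentral modulus and used it to rule out further group representations. Kirchberg and Vaillant (\cite{kv}) proved that $C^*$-algebras of subexponential growth are nuclear. Their hypothesis is an exact filtration by finite dimensional subspaces, which bounded commutators do not provide. Cipriani and Sauvageot (\cite{cs}) derived hyperfiniteness from the spectral growth of a Dirichlet form, whose Markov property is not available for a general $D$. To our knowledge the general case has not been settled. We prove the following.
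\begin{quotation}
\noindent\textit{A von Neumann algebra on a separable Hilbert space is generated by the algebra of a finitely summable spectral triple if and only if it is hyperfinite.}
\end{quotation}

Our starting point is the paper \cite{cp} of Chakraborty and Pal. They attach a spectral dimension to each homogeneous space of a compact quantum group, by minimising the summability of equivariant triples on the GNS space of the invariant state. They point out that the behaviour of spectral triples depends on the dense subalgebra chosen, and they use the action to select one. The result above is an obstruction that no change of dense subalgebra can remove.

The other issue raised in \cite{cp} is computability. The invariant was calculated there, and later in \cite{sau1,sau2,gs}, one family at a time from explicit representation theory. We give a single formula for all homogeneous spaces whose invariant state is a trace. It says that the spectral dimension is the exponent $d$ in the decay $n^{-d/2}$ of a canonical return probability, and that dropping equivariance does not change it. The conjecture of \cite{cp} on homogeneous manifolds is its commutative Lie group case.

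Section~2 fixes the terminology. Sections~3 and~4 contain the proof of the main theorem and are the core of the paper. The first bounds the spectrum of an operator $\sum x_ib_i$ with $x_i\in\cla''$ and $b_i\in\cla'$, and the second shows, by Takesaki duality, that this bound characterises hyperfiniteness whatever the type of the algebra. Section~5 is an application to nuclearity. Sections~6 and~7 establish the formula for the spectral dimension.

\section{Summability and the invariant}
Hilbert spaces are separable, and inner products are linear in the second variable. We write $\cll^p$ for the Schatten class and $\|\cdot\|_p$ for its norm. For $b\in\cll(\clh)$, the operator $\bar b$ is $b$ acting on the conjugate space $\overline{\clh}$. The letter $C$ denotes constants that may change from line to line.

\begin{dfn}\rm
A \textbf{spectral triple} $(\cla,\clh,D)$ consists of a unital *-subalgebra $\cla\subseteq\cll(\clh)$ and a self-adjoint operator $D$ with compact resolvent, such that each $a\in\cla$ preserves $\dom D$ and $[D,a]$ is bounded. It is \textbf{$p$-summable} if $(I+D^2)^{-p/2}\in\cll^1$, and \textbf{finitely summable} if this holds for some $p<\infty$.
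\end{dfn}

Let $N_D(t)$ be the number of eigenvalues of $D$ in $[-t,t]$, counted with multiplicity. For a $p$-summable triple, $N_D(t)\le Ct^p$ when $t\ge1$. Fix a smooth function $f:\bbr\to[0,1]$ supported in $[-1,1]$ with $f(0)=1$. Then $f(D/t)\to I$ strongly as $t\to\infty$, and
\begin{equation}\label{cutoff}
\rank f(D/t)\le N_D(t),\qquad \|[f(D/t),a]\|\le C_f\,t^{-1}\|[D,a]\|.
\end{equation}
The second inequality follows from Fourier inversion and $\|[e^{isD},a]\|\le|s|\,\|[D,a]\|$.

\begin{dfn}\rm
Let $1\le p<\infty$. A unital *-subalgebra $\cla\subseteq\cll(\clh)$ is \textbf{$p$-singular} if for every finite set $F\subseteq\cla$ there are finite rank operators $0\le T_k\le I$ such that $T_k\to I$ strongly and $\|[T_k,x]\|_p\to0$ for all $x\in F$.
\end{dfn}
This is the vanishing of Voiculescu's modulus $k_p$ on finite subsets of $\cla$. The next observation also goes back to him (\cite{voi90}).

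\begin{lmma}\label{singular}
If $(\cla,\clh,D)$ is $s$-summable, then $\cla$ is $p$-singular for every $p>\max(s,1)$.
\end{lmma}
\prf Take $T_k=f(D/k)$. By (\ref{cutoff}), $[T_k,x]$ has rank $O(k^s)$ and norm $O(k^{-1})$. Hence $\|[T_k,x]\|_p=O(k^{s/p-1})$.\qed

A von Neumann algebra is \textbf{hyperfinite} if it is the weak closure of an increasing sequence of finite dimensional unital *-subalgebras. We use the following known facts about algebras with separable predual.
\begin{enumerate}
\item[(F1)] Hyperfiniteness is equivalent to injectivity. It passes to corners, to images under normal representations, to weak closures of increasing unions, and to crossed products by $\bbr$. A semifinite algebra is hyperfinite if all its corners of finite trace are (\cite{con76}; \cite{tak3}, Chapters~XV and~XVI).
\item[(F2)] A finite von Neumann algebra $P$ is hyperfinite if $\|\sum_{i=1}^r cu_i\otimes\overline{cu_i}\|=r$ for every nonzero central projection $c\in P$ and all unitaries $u_1,\ldots,u_r\in P$ (\cite{haa}, Lemma~2.2, extending \cite{con76}).
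\item[(F3)] For every $M$ there are a semifinite algebra $N$ with separable predual and an action $\theta$ of $\bbr$ on $N$ such that $M\,\bar\otimes\,\cll(\ell^2)\cong N\rtimes_\theta\bbr$ (\cite{tak73}).
\end{enumerate}

Finally we recall the invariant of \cite{cp}. A \textbf{homogeneous space} of a compact quantum group $G$ is a unital $C^*$-algebra $A$ with an action $\tau:A\to A\otimes C(G)$ whose only fixed points are the scalars. It has a unique invariant state $\rho$. Let $\clh_\rho$ be the GNS space and $\Omega$ the cyclic vector. The action is implemented by a unitary representation $u$ of $G$ on $\clh_\rho$, and an operator $T$ is \textbf{equivariant} if $T\otimes I$ commutes with $u$. Let $\cla\subseteq\cll(\clh_\rho)$ be the image of the span of the spectral subspaces of $A$. The isotypic components of $\clh_\rho$ are finite dimensional, their algebraic direct sum is $\cla\Omega$, and the trivial one is $\bbc\Omega$ (\cite{boca,pod}).

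\begin{dfn}\rm
The \textbf{spectral dimension} $\Sdim(A,G,\tau)$ is the infimum of all $p>0$ for which there is a $p$-summable spectral triple $(\cla,\clh_\rho,D)$ with $D$ equivariant. It is $\infty$ if there is no such $p$.
\end{dfn}

\section{A spectral estimate}
Let $x_1,\ldots,x_r$ and $b_1,\ldots,b_r$ be contractions on $\clh$ such that every $x_i$ commutes with every $b_j$. Put
\[
z=\frac1r\sum_{i=1}^r x_ib_i,\qquad \beta=\Bigl\|\frac1r\sum_{i=1}^r b_i\otimes\bar b_i\Bigr\|\le 1 .
\]
For a word $w=(i_1,\ldots,i_m)$ write $x_w=x_{i_1}\cdots x_{i_m}$ and $b_w=b_{i_1}\cdots b_{i_m}$. Define
\[
\Psi_m(Y)=r^{-m}\sum_{|w|=m}b_wYx_w,\qquad Y\in\cll(\clh),\quad m\ge0 .
\]
Thus $\Psi_0(Y)=Y$ and $\Psi_m(I)=z^m$. The idea of cutting a high power of such an operator by an operator of finite rank comes from the work of Kirchberg and Vaillant (\cite{kv}). Our cutoff will commute with the $x_i$ only approximately, so we have to sum the errors.

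\begin{lmma}\label{decay}
For $1\le p<\infty$ and $Y\in\cll^p$, one has $\|\Psi_m(Y)\|\le\beta^{m/2p}\,\|Y\|_p$.
\end{lmma}
\prf For unit vectors $\xi,\eta$ we have $\langle\eta,\Psi_m(Y)\xi\rangle=\Tr(YK)$, where
\[
K=r^{-m}\sum_{|w|=m}|x_w\xi\rangle\langle b_w^*\eta| .
\]
Clearly $\|K\|_1\le1$. If $\zeta,\zeta'$ are unit vectors, the Cauchy--Schwarz inequality gives
\begin{align*}
|\langle\zeta,K\zeta'\rangle|^2
&=\Bigl|r^{-m}\sum_{|w|=m}\langle\zeta,x_w\xi\rangle\langle\eta,b_w\zeta'\rangle\Bigr|^2
\le r^{-m}\sum_{|w|=m}|\langle\eta,b_w\zeta'\rangle|^2\\
&=\Bigl\langle\eta\otimes\bar\eta,\Bigl(\frac1r\sum_i b_i\otimes\bar b_i\Bigr)^m(\zeta'\otimes\bar\zeta')\Bigr\rangle\le\beta^m .
\end{align*}
So $\|K\|\le\beta^{m/2}$. For the exponent $p'$ conjugate to $p$ we get $\|K\|_{p'}\le\|K\|_1^{1/p'}\|K\|^{1/p}\le\beta^{m/2p}$. Now apply H\"older's inequality to $\Tr(YK)$.\qed

\begin{lmma}\label{telescope}
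Suppose that $z$ is self-adjoint. Let $\gamma>\delta:=\beta^{1/2p}$, and let $P$ be the spectral projection of $z$ for $[\gamma,\infty)$. Then for every $T\in\cll^p$,
\[
\|PT\|\le\frac1{\gamma-\delta}\max_i\|[x_i,T]\|_p .
\]
\end{lmma}
\prf Separating the first letter of a word gives $\Psi_{m+1}(T)=\frac1r\sum_ib_i\Psi_m(Tx_i)$. Since $x_i$ commutes with every $b_w$, we also have $z\Psi_m(T)=\frac1r\sum_ib_i\Psi_m(x_iT)$. Therefore
\begin{equation}\label{step}
z\Psi_m(T)-\Psi_{m+1}(T)=\frac1r\sum_ib_i\Psi_m([x_i,T]).
\end{equation}
Let $y_m=g_m(z)$, where $g_m(\lambda)=\lambda^{-m}$ for $\lambda\ge\gamma$ and $g_m(\lambda)=0$ otherwise. Then $y_0=P$, $y_{m+1}z=y_m$ and $\|y_m\|\le\gamma^{-m}$. Multiply (\ref{step}) on the left by $y_{m+1}$ and add over $0\le m<n$. The left side telescopes, and we obtain
\[
PT-y_n\Psi_n(T)=\sum_{m=0}^{n-1}y_{m+1}\,\frac1r\sum_ib_i\Psi_m([x_i,T]).
\]
By lemma~\ref{decay}, $\|y_n\Psi_n(T)\|\le(\delta/\gamma)^n\|T\|_p\to0$. By the same lemma, the right side has norm at most $\sum_{m\ge0}\gamma^{-m-1}\delta^m\max_i\|[x_i,T]\|_p$.\qed

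The bound in the next proposition involves only the $b_i$. This is what allows the $x_i$ to leave the dense subalgebra.

\begin{ppsn}\label{estimate}
Let $\cla\subseteq\cll(\clh)$ be $p$-singular and let $M=\cla''$. For all contractions $x_1,\ldots,x_r\in M$ and $b_1,\ldots,b_r\in M'$, and every unit vector $\xi$,
\begin{equation}\label{main}
\operatorname{Re}\Bigl\langle\xi,\frac1r\sum_{i=1}^r x_ib_i\,\xi\Bigr\rangle\le\Bigl\|\frac1r\sum_{i=1}^r b_i\otimes\bar b_i\Bigr\|^{1/2p}.
\end{equation}
\end{ppsn}
\prf By Kaplansky's theorem the unit ball of $\cla$ is weakly dense in that of $M$. The left side of (\ref{main}) is weakly continuous in the $x_i$, and the right side does not depend on them. So we may assume $x_i\in\cla$. Add the $r$ pairs $(x_i^*,b_i^*)$ to the $r$ pairs $(x_i,b_i)$. This replaces $z$ by its real part and does not increase $\beta$, so we may also assume that $z$ is self-adjoint.

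Apply lemma~\ref{telescope} to finite rank operators $T_k\to I$ with $\|[x_i,T_k]\|_p\to0$. Then $PT_k$ tends to $P$ strongly and to $0$ in norm. Hence $P=0$ for every $\gamma>\beta^{1/2p}$, which says that $z\le\beta^{1/2p}I$.\qed

\section{Hyperfiniteness}
We first show that $p$-singularity does not depend on how the weak closure is represented. Let $\clf\subseteq\cll(\ell^2)$ be the span of the identity and the matrix units.

\begin{lmma}\label{stable}
Let $\cla\subseteq\cll(\clh)$ be $p$-singular. Then the algebraic tensor product $\cla\odot\clf\subseteq\cll(\clh\otimes\ell^2)$ is $p$-singular. So is $\pi(\cla)$, for every normal unital representation $\pi$ of $\cla''$ on a separable Hilbert space.
\end{lmma}
\prf Take finitely many elements $x\otimes y$ of $\cla\odot\clf$, and operators $T_k$ that work for the elements $x$. Let $Q_n$ be the projection onto the first $n$ coordinates of $\ell^2$. For large $n$ it commutes with all the elements $y$, and then
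\[
\|[T_k\otimes Q_n,x\otimes y]\|_p\le n^{1/p}\|y\|\,\|[T_k,x]\|_p .
\]
Letting $k=k(n)$ tend to infinity fast enough proves the first claim. In particular $\cla\otimes I$ is $p$-singular. Now $\pi$ is unitarily equivalent to the restriction of $a\mapsto a\otimes I$ to an invariant subspace. The projection onto that subspace commutes with $\cla\otimes I$, so compressing the approximate units to it proves the second claim.\qed

\begin{ppsn}\label{hyp}
If $\cla\subseteq\cll(\clh)$ is $p$-singular for some $p<\infty$, then $\cla''$ is hyperfinite.
\end{ppsn}
\prf Let $M=\cla''$. By (F3), $M\,\bar\otimes\,\cll(\ell^2)\cong N\rtimes_\theta\bbr$ with $N$ semifinite. Fix a faithful normal semifinite trace $\tr$ on $N$. Realise the crossed product on $\clk=L^2(\bbr,L^2(N,\tr))$, where it is generated by the operators
\[
(\pi(a)\xi)(t)=\theta_{-t}(a)\,\xi(t),\qquad(\lambda_s\xi)(t)=\xi(t-s),\qquad a\in N,\ s\in\bbr .
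\]
By lemma~\ref{stable}, the image of $\cla\odot\clf$ in $\cll(\clk)$ is $p$-singular. It is weakly dense in the crossed product. Hence (\ref{main}) holds for $N\rtimes_\theta\bbr$ acting on $\clk$.

Let $c\in N$ be a nonzero projection of finite trace, and let $u_1,\ldots,u_r$ be unitaries of $cNc$. Put
\[
x_i=\pi(u_i),\qquad(b_i\xi)(t)=\xi(t)\,u_i^* .
\]
The $b_i$ are contractions commuting with $\pi(N)$ and with the $\lambda_s$. Through the involution of $L^2(N,\tr)$, the tuple $(b_i)$ is unitarily equivalent to a multiple of $(\bar u_i)$. So
\[
\Bigl\|\sum_ib_i\otimes\bar b_i\Bigr\|=\Bigl\|\sum_iu_i\otimes\bar u_i\Bigr\| .
\]
For $\epsilon>0$ let $\xi_\epsilon\in\clk$ be the unit vector that equals $(2\epsilon\tr c)^{-1/2}c$ on $[-\epsilon,\epsilon]$ and vanishes elsewhere. Since $\theta$ is pointwise ultraweakly continuous,
\[
\langle\xi_\epsilon,x_ib_i\xi_\epsilon\rangle=\frac1{2\epsilon\tr c}\int_{-\epsilon}^{\epsilon}\tr\bigl(c\,\theta_{-t}(u_i)\,u_i^*\bigr)\,dt\ \longrightarrow\ \frac{\tr(u_iu_i^*)}{\tr c}=1
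\]
as $\epsilon\to0$. Inequality (\ref{main}) now gives $\|\sum_iu_i\otimes\bar u_i\|=r$.

A central projection of a corner of finite trace is itself a projection of finite trace in $N$. So, by (F2), every corner of $N$ of finite trace is hyperfinite. By (F1), $N$ is hyperfinite, then $N\rtimes_\theta\bbr$, and then its corner $M$.\qed

\begin{thm}\label{thm:main}
For a von Neumann algebra $M$ on a separable Hilbert space $\clh$, the following are equivalent.
\begin{enumerate}
\item $M$ is hyperfinite.
\item $M=\cla''$ for a spectral triple $(\cla,\clh,D)$ that is $p$-summable for every $p>0$.
\item $M=\cla''$ for a finitely summable spectral triple $(\cla,\clh,D)$.
\item $M=\cla''$ for an algebra $\cla$ that is $p$-singular for some $p<\infty$.
\end{enumerate}
In particular, the algebra of every finitely summable spectral triple has hyperfinite weak closure.
\end{thm}
\prf That 2 implies 3 is trivial, that 3 implies 4 is lemma~\ref{singular}, and that 4 implies 1 is proposition~\ref{hyp}.

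For the remaining implication we adapt the construction of Christensen and Ivan (\cite{ci}). Let $M$ be the weak closure of $\cla=\bigcup_kF_k$, where the $F_k$ are increasing finite dimensional unital *-subalgebras. Let $(e_j)$ be a total sequence in $\clh$. Let $Q_k$ be the projection onto $F_ke_1+\cdots+F_ke_k$, and put $Q_0=0$. Define
\[
D=\sum_{k\ge1}\exp(k+\rank Q_k)\,(Q_k-Q_{k-1}).
\]
This operator is $p$-summable for all $p>0$. An element $a\in F_j$ commutes with $Q_k$ for all $k\ge j$. So it preserves $\dom D$, and $[D,a]=[DQ_j,a]$ is bounded.\qed

\begin{crlre}\label{block}
Let $x_i=y_i+k_i$ for $1\le i\le r$, where the $y_i$ are block diagonal for one decomposition of $\clh$ into finite dimensional subspaces, and $k_i\in\cll^p$ with $p<\infty$. Then the $x_i$ generate a hyperfinite von Neumann algebra.
\end{crlre}
\prf We may take $p\ge1$. Let $Q_n$ be the projection onto the first $n$ blocks. Then $[Q_n,x_i]=[Q_n,k_i]\to0$ in $\cll^p$. By the Leibniz rule, the unital *-algebra generated by the $x_i$ is $p$-singular.\qed

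\begin{crlre}
If a homogeneous space $A$ of a compact quantum group has finite spectral dimension, then $A$ generates a hyperfinite von Neumann algebra on $\clh_\rho$. If that von Neumann algebra is not hyperfinite, then none of its weakly dense subalgebras has a finitely summable spectral triple, equivariant or not, in any faithful normal representation.
\end{crlre}
For the dual of a nonamenable group $\Gamma$, this extends Connes' theorem from the reduced group $C^*$-algebra to every weakly dense subalgebra of the group von Neumann algebra.

\section{Subalgebras generated by H\"older elements}
Let $B$ be a unital $C^*$-algebra. A \textbf{filtration of polynomial growth} is an increasing sequence $\bbc I=V_0\subseteq V_1\subseteq\cdots$ of *-closed subspaces with dense union, such that $V_jV_k\subseteq V_{j+k}$ and $\dim V_k\le C(1+k)^d$ for some $d$. Call $x\in B$ a \textbf{H\"older element} if $\dist(x,V_k)=O(k^{-\alpha})$ for some $\alpha>0$.

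The algebra $B$ is nuclear by \cite{kv}. Unless it is of type I, it nevertheless has non-nuclear $C^*$-subalgebras (\cite{bla}). We show that these can never be generated by H\"older elements.

\begin{thm}
Any set of H\"older elements of $B$ generates a nuclear $C^*$-algebra.
\end{thm}
\prf Nuclearity passes to ideals and inductive limits. So it suffices to treat the closure $A$ of the unital *-algebra $\cla$ generated by finitely many H\"older elements. Choose $\alpha\in(0,1]$ that works for all the generators. Since $V_kV_k\subseteq V_{2k}$, it works for every element of $\cla$.

Let $\omega$ be a state of $A$. Extend it to $B$, and let $(\pi,\clh,\xi)$ be the GNS representation of the extension. Let $Q_k$ be the projection onto $\pi(V_k)\xi$, and put $D=\sum_{k\ge1}k(Q_k-Q_{k-1})$. If $v\in V_k$, then both $\pi(v)$ and $\pi(v)^*$ raise eigenvalues of $D$ by at most $k$. So $\pi(v)=\sum_{|l|\le k}v_l$, where the $v_l$ are the Fourier coefficients of $t\mapsto e^{itD}\pi(v)e^{-itD}$. They satisfy $\|v_l\|\le\|v\|$ and $[D,v_l]=lv_l$. Hence $\|[D,\pi(v)]\|\le k(k+1)\|v\|$.

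Let $x\in\cla$ and $T_m=f(D/m)$. Approximate $x$ by an element of $V_k$, with $k=\lceil m^{1/3}\rceil$. Then (\ref{cutoff}) gives
\[
\|[T_m,\pi(x)]\|\le C(k^2m^{-1}+k^{-\alpha})\le Cm^{-\alpha/3},\qquad\rank T_m\le Cm^d .
\]
So $\pi(\cla)$ is $p$-singular for $p>\max(1,3d/\alpha)$, and $\pi(A)''$ is hyperfinite by proposition~\ref{hyp}. Restricting to the closure of $\pi(A)\xi$, we see that the GNS representation of $\omega$ generates an injective algebra. As $\omega$ was arbitrary, $A^{**}$ is injective, and therefore $A$ is nuclear (\cite{ce}).\qed

\begin{xmpl}\rm
Filter a noncommutative torus by the degree of monomials. Smooth elements are H\"older, so every $C^*$-subalgebra generated by smooth elements is nuclear. In the CAR algebra, take $V_k=M_{2^j}(\bbc)$ for $2^j\le k<2^{j+1}$. Then any family of elements $x$ for which $\dist(x,M_{2^j}(\bbc))$ decays exponentially in $j$ generates a nuclear algebra.
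\end{xmpl}

\section{An entropy bound}
We now turn from finiteness of the dimension to its value. In this section $x_0=2^{-1/2}I$, and $x_1,\ldots,x_r$ are self-adjoint operators on $\clh$ with $\sum_{j=0}^rx_j^2=I$. Put
\[
\Phi(Y)=\sum_{j=0}^rx_jYx_j,\qquad L(T)=\Bigl(\sum_{j=0}^r\|[T,x_j]\|^2\Bigr)^{1/2}.
\]
The map $\Phi$ is unital, completely positive and trace preserving. Write $S(\sigma)=-\Tr(\sigma\log\sigma)$ for the entropy of a density matrix. The argument below is an operator version of Nash's comparison of entropy with displacement (\cite{nash}; see \cite{ek} for random walks on groups).

\begin{lmma}\label{increment}
Let $\sigma$ be a density matrix of finite rank, and put $\sigma'=\Phi(\sigma)$ and $h=S(\sigma')-S(\sigma)$. Then $h\ge0$, and for every bounded operator $T$,
\[
\sum_j\|[x_j,\sigma]\|_1^2\le36h,\qquad|\Tr(T(\sigma-\sigma'))|\le3L(T)\sqrt h .
\]
\end{lmma}
\prf Let $(e_l)$ and $(e'_k)$ be orthonormal eigenbases of $\sigma$ and $\sigma'$, with eigenvalues $s_l$ and $s'_k$. The matrix $P_{kl}=\sum_j|\langle e'_k,x_je_l\rangle|^2$ is doubly stochastic, and $s'_k=\sum_lP_{kl}s_l$. Using $a\log(a/b)\ge2a-2\sqrt{ab}$ and $\sum_{k,l}P_{kl}s_l=\sum_{k,l}P_{kl}s'_k=1$, we get
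\[
h=\sum_{k,l}P_{kl}\,s_l\log\frac{s_l}{s'_k}\ \ge\ \sum_{k,l}P_{kl}\Bigl(\sqrt{s_l}-\sqrt{s'_k}\Bigr)^2=\sum_j\|x_j\sigma^{1/2}-\sigma'^{1/2}x_j\|_2^2 .
\]
The term $j=0$ shows that $\|\sigma^{1/2}-\sigma'^{1/2}\|_2^2\le2h$. By the triangle inequality,
\[
\Bigl(\sum_j\|[x_j,\sigma^{1/2}]\|_2^2\Bigr)^{1/2}\le(1+\sqrt2)\sqrt h\le3\sqrt h .
\]
Since $\|[x_j,\sigma]\|_1\le2\|[x_j,\sigma^{1/2}]\|_2$, the first inequality follows. For the second, note that $\sigma-\sigma'=\frac12\sum_j[x_j,[x_j,\sigma]]$, so that $\Tr(T(\sigma-\sigma'))=\frac12\sum_j\Tr([T,x_j][x_j,\sigma])$.\qed

Suppose now that the $x_j$ belong to the algebra of a spectral triple $(\cla,\clh,D)$. Let $\sigma_0$ be a density matrix of finite rank with range in $\dom D$, and put $\sigma_n=\Phi^n(\sigma_0)$. Each $\sigma_n$ again has finite rank and range in $\dom D$. From $Dx_j=x_jD+[D,x_j]$ and the triangle inequality,
\[
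\|D\sigma_{n+1}^{1/2}\|_2=\Bigl(\sum_j\|Dx_j\sigma_n^{1/2}\|_2^2\Bigr)^{1/2}\le\|D\sigma_n^{1/2}\|_2+L(D).
\]
Therefore
\begin{equation}\label{moment}
\|D\sigma_n^{1/2}\|_2\le C(1+n).
\end{equation}
We shall combine this with the Gibbs inequality $S(\sigma)\le\Tr(\sigma K)+\log\Tr e^{-K}$, where $K$ is a positive function of $D$.

\begin{ppsn}\label{lower}
Suppose that the triple is $p$-summable, and let $e$ be any projection of rank one. Then there is $c>0$ such that $\|\Phi^n(e)\|_2^2\ge c\,(n\log n)^{-p/2}$ for all large $n$.
\end{ppsn}
\prf Choose a unit vector $\zeta\in\dom D$ such that $\sigma_0=|\zeta\rangle\langle\zeta|$ satisfies $\|\sigma_0-e\|_1\le\frac14$. Then $\|\sigma_n-\Phi^n(e)\|_1\le\frac14$ for all $n$. The Gibbs inequality with $K=\frac p2\log(I+D^2)$, concavity of the logarithm and (\ref{moment}) give $S(\sigma_n)\le C\log n$ for $n\ge2$.

Let $T=f(D/t)$, so that $L(T)\le C/t$. Add up the second inequality of lemma~\ref{increment} over $n$ steps. The entropy increments sum to $S(\sigma_n)$, so Cauchy--Schwarz yields
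\[
\Tr(T\sigma_n)\ge\langle\zeta,T\zeta\rangle-3L(T)\sqrt{nS(\sigma_n)}\ge\langle\zeta,T\zeta\rangle-Ct^{-1}\sqrt{n\log n}.
\]
Take $t=8C\sqrt{n\log n}$, with the constant $C$ of this last bound. For large $n$ the right side is at least $\frac34$, and hence $\Tr(T\Phi^n(e))\ge\frac12$. Thus
\[
\tfrac14\le\|T\|_2^2\,\|\Phi^n(e)\|_2^2\le N_D(t)\,\|\Phi^n(e)\|_2^2 .
\]
Since $N_D(t)=O(t^p)$, the result follows.\qed

For finite von Neumann algebras the same lemma weakens the hypothesis of theorem~\ref{thm:main}.

\begin{ppsn}\label{finite}
Let $(\cla,\clh,D)$ be a spectral triple with $\Tr e^{-t|D|}<\infty$ for all $t>0$. If $M=\cla''$ is finite, then it is hyperfinite.
\end{ppsn}
\prf We may enlarge $\cla$ to the algebra of all elements of $M$ that, together with their adjoints, preserve $\dom D$ and have bounded commutator with $D$. Let $\tr$ be a faithful normal tracial state of $M$. Fix $\epsilon>0$ and a finite set $F$ of self-adjoint elements of $\cla$. Take for $x_1,\ldots,x_{r-1}$ small nonzero multiples of the elements of $F$, and let $x_r=(\frac12I-\sum_{j=1}^{r-1}x_j^2)^{1/2}$. The binomial series shows that $x_r\in\cla$.

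Choose $\sigma_0$ as above, defining a state of $M$ within $\epsilon$ of $\tr$ in norm. As $\tr\circ\Phi=\tr$ on $M$, every $\sigma_n$ has the same property. The Gibbs inequality with $K=t|D|$ and (\ref{moment}) give $\limsup S(\sigma_n)/n\le Ct$ for all $t>0$. So some entropy increments are arbitrarily small. By lemma~\ref{increment}, some $\sigma_n$ satisfies $\|[a,\sigma_n]\|_1\le\epsilon$ for all $a\in F$.

Passing to a weak* limit over $F$ and $\epsilon$, we get a state $\omega$ of $\cll(\clh)$ with $\omega|_M=\tr$ and $\omega(aY)=\omega(Ya)$ for all $a\in\cla$ and $Y\in\cll(\clh)$. Both $|\omega(aY)|$ and $|\omega(Ya)|$ are at most $\|Y\|\tr(a^*a)^{1/2}$, so this identity extends to $a\in M$. Thus $\omega$ is a hypertrace for $M$ extending $\tr$, and $M$ is injective (\cite{con76}).\qed

\section{Homogeneous spaces with an invariant trace}
Let $(A,G,\tau)$ be a homogeneous space whose invariant state $\rho$ is a trace. Then $\Omega$ is separating for $\cla$. Call a nonzero finite dimensional subspace $E\subseteq\cla$ \textbf{admissible} if it is *-closed and $G$-invariant. The algebra $\cla$ is the union of an increasing sequence of admissible subspaces.

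Fix an admissible $E$. Since $\rho$ is a trace, $E$ has an orthonormal basis $y_1,\ldots,y_r$ of self-adjoint elements. Write $\tau(y_j)=\sum_iy_i\otimes v_{ij}$. The matrix $(v_{ij})$ is unitary and its entries are self-adjoint, so $\sum_jv_{ij}v_{kj}=\delta_{ik}I$. For an equivariant operator $Y$ it follows that
\[
u\Bigl(\sum_jy_jYy_j\otimes I\Bigr)u^*=\sum_{i,j,k}y_iYy_k\otimes v_{ij}v_{kj}=\sum_iy_iYy_i\otimes I .
\]
So $\sum_jy_jYy_j$ is equivariant. Every equivariant operator has $\Omega$ as an eigenvector, and taking $Y=I$ gives $\sum_jy_j^2=rI$. Hence
\[
x_0=2^{-1/2}I,\qquad x_j=(2r)^{-1/2}y_j\quad(1\le j\le r)
\]
is a family as in section~6, and its map $\Phi$ preserves equivariant operators. Let $e$ be the projection onto $\bbc\Omega$.

\begin{dfn}\rm
The \textbf{return probabilities} of $E$ and their \textbf{decay exponent} are
\[
R_n(E)=\sum_{j_1,\ldots,j_n=0}^r|\rho(x_{j_1}\cdots x_{j_n})|^2,\qquad\kappa(E)=\limsup_{n\to\infty}\frac{-2\log R_n(E)}{\log n}.
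\]
\end{dfn}
Note that $R_n=R_n(E)$ equals $\Tr(e\,\Phi^n(e))$, which does not depend on the basis. As $\Phi^n(e)$ is equivariant,
\begin{equation}\label{eigen}
\Phi^n(e)\Omega=R_n\Omega .
\end{equation}
On the Hilbert space $\cll^2$, the map $\Phi$ is the average of the identity and a self-adjoint contraction. So $R_n=\int_0^1\lambda^n\,d\mu(\lambda)$ for a probability measure $\mu$. Consequently $R_n$ is decreasing, and
\begin{equation}\label{moments}
R_{2n}=\|\Phi^n(e)\|_2^2,\qquad R_{n+1}\ge R_n^{1+1/n}.
\end{equation}
Also $R_n\ge2^{-n}>0$, from the term with all indices zero.

The next lemma is where homogeneity enters. It turns an average quantity into a bound in operator norm.

\begin{lmma}\label{approx}
The operator $T_n=R_{2n}^{-1}\Phi^{2n}(e)$ is equivariant and satisfies
\[
0\le T_n\le I,\qquad T_n\Omega=\Omega,\qquad\Tr T_n=R_{2n}^{-1},\qquad\|[T_n,x_j]\|^2\le-\frac1n\log R_{2n}.
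\]
\end{lmma}
\prf Only the two upper bounds need proof. Since $\rho$ is a trace, $\clh_\rho\otimes\clh_\rho$ is a Hilbert $\cla$-bimodule under $a(y\Omega\otimes y'\Omega)b=ay\Omega\otimes y'b\Omega$. Put
\[
\xi_n=\sum_{|w|=n}x_w\Omega\otimes x_w^*\Omega,\qquad\text{so that}\quad\sum_jx_j\xi_nx_j=\xi_{n+1}.
\]
As $w$ and $w'$ run over words of lengths $n$ and $m$, the product $x_{w'}x_w^*$ runs over words of length $n+m$. By traciality,
\begin{equation}\label{kernel}
\langle a\xi_n,\xi_mb\rangle=\sum_{w,w'}\rho(a^*x_{w'}x_w^*)\,\rho(x_wx_{w'}^*b)=\langle a\Omega,\Phi^{n+m}(e)\,b\Omega\rangle .
\end{equation}
Use this for the pairs $(a^*a,I)$ and $(I,bb^*)$, together with (\ref{eigen}). We obtain
\begin{equation}\label{bitrace}
\langle a\xi_n,a\xi_m\rangle=R_{n+m}\|a\Omega\|^2,\qquad\langle\xi_nb,\xi_mb\rangle=R_{n+m}\|b\Omega\|^2 .
\end{equation}
Equations (\ref{kernel}) and (\ref{bitrace}) with $m=n$ give $\|T_n\|\le1$.

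Next, (\ref{kernel}) gives $R_{2n}\langle a\Omega,[T_n,x_j]\,b\Omega\rangle=\langle a\xi_n,(\xi_nx_j-x_j\xi_n)b\rangle$. Expanding the square and using (\ref{bitrace}),
\[
\sum_j\|(\xi_nx_j-x_j\xi_n)b\|^2=2R_{2n}\|b\Omega\|^2-2\operatorname{Re}\langle\xi_nb,\xi_{n+1}b\rangle=2(R_{2n}-R_{2n+1})\|b\Omega\|^2 .
\]
Therefore, by (\ref{moments}),
\[
\|[T_n,x_j]\|^2\le2\Bigl(1-\frac{R_{2n+1}}{R_{2n}}\Bigr)\le2\bigl(1-R_{2n}^{1/2n}\bigr)\le-\frac1n\log R_{2n}.
\]
\qed

\begin{thm}\label{thm:formula}
For every homogeneous space of a compact quantum group whose invariant state is a trace,
\[
\Sdim(A,G,\tau)=\sup\{\kappa(E):E\text{ admissible}\}.
\]
The same value is obtained if equivariance of $D$ is dropped from the definition of the spectral dimension.
\end{thm}
\prf Denote the supremum by $\kappa$. Let $(\cla,\clh_\rho,D)$ be any $p$-summable spectral triple. Proposition~\ref{lower} and (\ref{moments}) give $R_{2n}(E)\ge c\,(n\log n)^{-p/2}$ for large $n$. Since $R_n(E)$ is decreasing, $\kappa(E)\le p$ for each $E$. Thus $\kappa\le p$.

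Conversely, let $s>\kappa$, and let $E_1\subseteq E_2\subseteq\cdots$ be admissible subspaces with union $\cla$. For each $m$ we have $R_n(E_m)\ge n^{-s/2}$ for large $n$. Let $T_{m,k}$ be the operator of lemma~\ref{approx} for $E_m$, with $2n=4^k$. Its commutators with a basis of $E_m$ are $O(\sqrt k\,2^{-k})$ as $k\to\infty$. So there are integers $k_1<k_2<\cdots$ such that for $k\ge k_m$,
\[
\Tr T_{m,k}\le2^{ks},\qquad\|[T_{m,k},a]\|\le k2^{-k}\|a\Omega\|\quad(a\in E_m).
\]
Put $S_k=T_{m,k}$ for $k_m\le k<k_{m+1}$. Then $\sum_k2^kk^{-3}\|[S_k,a]\|<\infty$ for every $a\in\cla$. Since $(I-S_k)a\Omega=-[S_k,a]\Omega$, the series
\[
D=\sum_{k\ge k_1}2^kk^{-3}(I-S_k)
\]
converges on $\cla\Omega$. It defines a positive equivariant operator on each of the finite dimensional isotypic components. So its closure is self-adjoint and equivariant, and has a basis of eigenvectors. The commutators $[D,a]$ are bounded on the $\cla$-invariant core $\cla\Omega$, and therefore $\cla$ preserves $\dom D$.

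Finally, $D\ge2^kk^{-3}(I-S_k)$ as quadratic forms, and $S_k$ has at most $2^{ks+1}$ eigenvalues in $[\frac12,1]$. By the min-max principle, $D$ has at most $2^{ks+1}$ eigenvalues smaller than $2^{k-1}k^{-3}$. Hence $D$ has compact resolvent and is $p$-summable for every $p>s$. So $\Sdim(A,G,\tau)\le\kappa$, and both assertions follow.\qed

In particular, in the tracial case the spectral dimension depends only on the pair $(\cla,\rho)$, and not on the quantum group that acts.

\begin{xmpl}\rm
Let $G$ be the dual of a countable group, acting on itself, and let $E$ be the span of a finite symmetric subset. Then $R_n(E)$ is the return probability of the lazy simple random walk with steps in that subset. This explains the terminology. Theorem~\ref{thm:formula} contains, at the level of exponents, the classical link between return probability and volume growth (\cite{vsc}). Its analogue for discrete quantum groups was proposed in \cite{bv}.
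\end{xmpl}

\begin{xmpl}\rm
Let $A=C(K/H)$, where $K$ is a compact Lie group and $H$ is a closed subgroup. The functions $x_0,\ldots,x_r$ map $K/H$ equivariantly onto a $K$-orbit $Y$ in the unit sphere of $\bbr^{r+1}$. They carry the invariant measure to the normalised Riemannian volume of $Y$. Since $x_0=2^{-1/2}$, any two points of $Y$ have nonnegative inner product, and
\[
R_n(E)=\int_Y\int_Y\bigl(1-\tfrac12|y-y'|^2\bigr)^n\,dy\,dy'\ \asymp\ n^{-\dim Y/2}.
\]
Thus $\kappa(E)=\dim Y\le\dim K/H$. By the Peter--Weyl theorem and the descending chain condition for closed subgroups, the map onto $Y$ is injective for large $E$. So the spectral dimension is $\dim K/H$, as conjectured in \cite{cp} and verified for spheres in \cite{sau1,sau2}. In this commutative case the lower bound is also within reach of Voiculescu's results on commuting tuples (\cite{voi79}).
\end{xmpl}

\section{Concluding remarks}
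\begin{enumerate}
\item
Theorem~\ref{thm:main} shows that a von Neumann algebra by itself has only two possible dimensions, $0$ and $\infty$. Intermediate values appear only after a dense subalgebra is fixed, as it is in \cite{cp}. For a fixed subalgebra, hyperfiniteness is not sufficient. The Cuntz algebras are nuclear, yet have infinite spectral dimension (\cite{cp}).

\item
Some growth condition on $D$ is necessary. The word length operator of a nonabelian free group of finite rank has $\Tr e^{-t|D|}<\infty$ for large $t$, and the von Neumann algebra is finite but not hyperfinite. So proposition~\ref{finite} is sharp. We do not know whether it remains true for algebras that are not finite. The proof of proposition~\ref{hyp} needs the exponential gain in lemma~\ref{decay} to absorb the error made in approximating elements of $\cla''$ by elements of $\cla$, and this confines it to Schatten classes.

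\item
Theorem~\ref{thm:main} covers all homogeneous spaces, but theorem~\ref{thm:formula} does not cover the $q$-deformed examples of \cite{cp}, whose invariant states are not traces. Proposition~\ref{lower} still gives lower bounds for them. What fails is the construction in lemma~\ref{approx}, and we have no closed formula to offer in that case.
\end{enumerate}

\end{document}
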